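\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Hs}{\mathscr H}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\graph}{graph}

\title{The energy scale of Aviles--Giga functionals in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the minimum of $\int_\Omega \e|\nabla^2u|^2+\e^{-1}(1-|\nabla u|^2)^2$ under clamped boundary conditions on bounded $C^2$ domains $\Omega\subset\R^n$. For $n\ge5$ we prove that it equals $\e^{1-o(1)}$, and that every $1$-Lipschitz function vanishing on $\partial\Omega$ can be reached at this cost. In every dimension we prove the lower bound $c\,\e\log^2(1/\e)$ whenever the distance function has a fold. This bound is attained on periodic slabs of large dimension. For $n=3,4$ we obtain the upper bound $C\e^{0.685}$.
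\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Let $\Omega\subset\R^n$ be a bounded open set of class $C^2$. The functionals
\[
F_\e(u,\Omega):=\int_\Omega\Big(\e|\nabla^2u|^2+\frac1\e\big(1-|\nabla u|^2\big)^2\Big)dx
\]
go back to the work of Aviles and Giga \cite{AG87} on smectic liquid crystals. We minimize them in
\[
\Lambda(\Omega):=\Big\{u\in W^{2,2}(\Omega): u=0\text{ and }\frac{\partial u}{\partial n}=-1\text{ on }\partial\Omega\Big\}.
\]
Let $d$ be the signed distance from $\partial\Omega$, positive in $\Omega$. It is semiconcave in $\Omega$, and we denote by $J\subset\Omega$ the jump set of $\nabla d$. We say that $d$ \emph{has a fold} if $\Hs^{n-1}(J)>0$. This happens, for instance, in an ellipsoid with a unique shortest axis.

The classical picture is that folds carry an energy of order one, and that this energy selects the limit of minimizers among the solutions of $|\nabla u|=1$. For planar ellipses the picture is confirmed by \cite{JK00} and \cite{Mar21}, and the selected solution is $d$. For $n\ge3$ even the order of magnitude of the minimum was, to our knowledge, unknown. We determine its exponent in every dimension $n\ge5$.

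\begin{theorem}\label{T_main}
Let $n\ge5$ and let $\Omega\subset\R^n$ be a bounded open set of class $C^2$. Then
\[
\lim_{\e\to0}\frac{\log\min_{\Lambda(\Omega)}F_\e(\cdot,\Omega)}{\log\e}=1.
\]
If $d$ has a fold, then for every $\alpha<1$ and all small $\e$
\[
c\,\e\log^2\frac1\e\le\min_{\Lambda(\Omega)}F_\e(\cdot,\Omega)\le C_\alpha\,\e^\alpha,\qquad c=c(\Omega)>0.
\]
\end{theorem}

The two inequalities are separate results. Let $\delta$ be the exponent of the Apollonian disc packing. We only use that $\delta<1.315$ \cite{Boy73}. Set
\[
\alpha_3=\alpha_4:=2-\delta>0.685,\qquad\qquad\alpha_n:=1\quad\text{for }n\ge5.
\]

\begin{theorem}\label{T_upper}
Let $n\ge3$ and $\alpha<\alpha_n$. For every $1$-Lipschitz function $u_0$ on $\overline\Omega$ vanishing on $\partial\Omega$ there are $u_\e\in\Lambda(\Omega)$ such that $u_\e\to u_0$ uniformly and $\e^{-\alpha}F_\e(u_\e,\Omega)\to0$.
\end{theorem}

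\begin{theorem}\label{T_lower}
Let $n\ge2$. There is $c>0$ such that $F_\e(\cdot,\Omega)\ge c\,\e$ on $\Lambda(\Omega)$. If $d$ has a fold, then $F_\e(\cdot,\Omega)\ge c\,\e\log^2(1/\e)$ on $\Lambda(\Omega)$ for all small $\e$.
\end{theorem}

Suppose that $n\ge5$ and that $d$ has a fold. These theorems identify the $\Gamma$-limit in $L^1$ of $\e^{-\alpha}F_\e$ on $\Lambda(\Omega)$ for every $\alpha\ge0$. For $\alpha<1$ it is zero on the $1$-Lipschitz functions vanishing on $\partial\Omega$, and $+\infty$ elsewhere. For $\alpha\ge1$ it is identically $+\infty$. No power of $\e$ therefore produces a limit functional which selects a solution of the eikonal equation.

The scale $\e\log^2(1/\e)$ does occur. The proof of Theorem \ref{T_lower} also applies to the periodic slab $(0,2)\times\T^{n-1}$, and there the bound is optimal.

\begin{theorem}\label{T_slab}
There is $n_1$ such that for $n\ge n_1$, $\Omega=(0,2)\times\T^{n-1}$ and all small $\e$
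\[
c\,\e\log^2\frac1\e\le\min_{\Lambda(\Omega)}F_\e(\cdot,\Omega)\le C\,\e\log^2\frac1\e.
\]
\end{theorem}

\subsection{Previous results}
In the plane, gradients of sequences with bounded energy are precompact \cite{ADLM99,DMKO01}. For limits with $\nabla u\in BV$, the optimal energy is a multiple of the integral of the cube of the jump \cite{JK00,ADLM99,CDL07,Pol07}. See \cite{LLP26} for a recent account of the planar theory. De Lellis \cite{DL02} showed by an example that the one-dimensional ansatz behind this formula fails for $n\ge3$.

The mechanism which lowers the energy in $\R^3$ is familiar to physicists. Part of a fold can be replaced by a focal conic domain, which is singular only along two curves. Bidaux, Boccara, Sarma, de Seze, de Gennes and Parodi \cite{BBS73} proposed to arrange such domains in an Apollonian pattern, and derived power laws involving $\delta$. Kl\'eman and Lavrentovich \cite{KL00} used this pattern to model grain boundaries. Sethna and Kl\'eman \cite{SK82} combined focal conic domains with spherical layers. The Lorentz and conformal symmetries of these configurations are described in \cite{ACMK10,AKM12}. We use all of these ideas, and the exponent $\alpha_3$ is the one that the Apollonian pattern suggests.

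The main new observation is that the anomalous exponent disappears in dimension five. A fold then has four tangential directions, and two Apollonian patterns placed in orthogonal planes can be superposed \emph{exactly}. The codimensions of their residual sets add up, and $2(2-\delta)>1$.

\subsection{Sobolev solutions of the eikonal equation}
We derive Theorem \ref{T_upper} from a result on exact solutions. Its constants must remain bounded when the gradient of the function to be approximated approaches the unit sphere, because this happens near $\partial\Omega$.

\begin{theorem}\label{T_sobolev}
Let $n\ge3$, $3/2<p<1+\alpha_n$ and $K>0$. Let $U\in C^2(\R^n)$ satisfy $|\nabla U|<1$ and
\begin{equation}\label{E_curv}
\big|\nabla^2U(x)[\xi,\xi]\big|\le K\big(|\xi|^2-(\nabla U(x)\cdot\xi)^2\big)\qquad\forall x,\xi\in\R^n.
\end{equation}
Then there is $u\in W^{2,p}_\loc(\R^n)$ with $|\nabla u|=1$ a.e. such that
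\[
|u-U|\le\frac CK\big(1-|\nabla U|^2\big),\qquad\qquad\int_B|\nabla^2u|^p\,dx\le CK^p|B|
\]
for every ball $B$ of radius at least $1/K$. The constant $C$ depends only on $n$ and $p$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T_upper}]
Fix $p$ with $\max\{\alpha,1/2\}<p-1<\alpha_n$. Let $t_0>0$ be so small that $d$ is $C^2$ near $\{|d|\le2t_0\}$. As $t_0\to0$, we can approximate $u_0$ uniformly by functions $u_1\in C_c^\infty(\{d>2t_0\})$ with $|\nabla u_1|<1$. By a diagonal argument it suffices to fix $t_0$ and $u_1$, and to construct $u_\e$ with the required energy and with $\limsup_{\e\to0}\|u_\e-u_1\|_\infty\le2t_0$.

Let $\theta\in C_c^\infty((-2t_0,2t_0);[0,1])$ be equal to $1$ on $[-t_0,t_0]$, and define
\[
K=\frac5{t_0}\log\frac1\e,\qquad\Theta(t)=\int_0^t\frac{\theta(s)\,ds}{1+\e^4\cosh(Ks)},\qquad U=\Theta(d)+u_1.
\]
Then $0\le\Theta'<1$ and $|\Theta''|\le CK(1-\Theta'^2)$. Since $\nabla^2d\,\nabla d=0$ on $\{|d|\le2t_0\}$, for small $\e$ the function $U$ satisfies \eqref{E_curv} with $CK$ in place of $K$. Let $u$ be given by Theorem \ref{T_sobolev}. Then $\|u-U\|_\infty\to0$, and $|u-d|\le C\e^4$ on $\{|d|\le4\e\}$.

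Let $v$ be a standard mollification of $u$ at scale $\e$. We have $|\nabla^2v|\le C/\e$. Moreover $1-|\nabla v(x)|^2\in[0,1]$ is the variance of $\nabla u$ with respect to the mollifier centered at $x$. By the Poincar\'e inequality,
\[
\big(1-|\nabla v(x)|^2\big)^2\le C\e^{p-n}\int_{B_\e(x)}|\nabla^2u|^p.
\]
Hence $F_\e(v,\Omega)\le C\e^{p-1}K^p=o(\e^\alpha)$.

On $\{0<d<2\e\}$ we have $|\nabla^j(v-d)|\le C\e^{2-j}$ for $j=0,1,2$. We obtain $u_\e$ by interpolating between $d$ and $v$ with a cutoff in $\{\e<d<2\e\}$. The energy of $u_\e$ in $\{d<2\e\}$ is $O(\e^2)$.
\end{proof}

The proof of Theorem \ref{T_sobolev} takes three sections. In Section \ref{S_pack} we construct the pattern which replaces a flat fold. In Section \ref{S_fold} we transplant it to the fold between two cones. In Section \ref{S_sobolev} we approximate $U$ by a maximum of cones and remove all its folds. Theorems \ref{T_lower} and \ref{T_slab} are proved in Sections \ref{S_lower} and \ref{S_slab}. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$.

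\subsection{Related results}
\subsubsection{Square roots of non-negative functions}
The lower bound is based on the integration by parts behind the inequality $\int|\nabla f|^4f^{-2}\lesssim\int|\nabla^2f|^2$ of Lions and Villani \cite{LV95}. We apply it to $f=d-u$. It shows that growing from size $\sqrt\e$ to size one along the rays of $d$ costs $\log^2(1/\e)$ in Dirichlet energy.

\subsubsection{Dimensions three and four}
Here we do not determine the exponent. When $d$ has a fold, we only place the minimum between $c\,\e\log^2(1/\e)$ and $C\e^{0.685}$.

\subsubsection{The limit of minimizers}
Our results do not decide whether minimizers converge to $d$ for $n\ge3$. For $n\ge5$ they show that the answer depends on corrections to the energy which are finer than any power of $\e$.

\section{Packings}\label{S_pack}

The flat fold $(\xi,z)\mapsto|z|$, with $\xi\in\R^m$ and $m=n-1$, will be replaced by $\sqrt{z^2+S(\xi)}$. This function solves the eikonal equation if
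\begin{equation}\label{E_S}
|\nabla S|^2=4S,
\end{equation}
and it has no fold where $S>0$. The sum of two solutions of \eqref{E_S} with orthogonal gradients is again a solution.

\subsection{Capsules}
\begin{definition}
A \emph{capsule} in $\R^m$, $m\ge2$, is a set $C=\{\rho_C<r_C\}$, where $r_C>0$, $\rho_C=\dist(\cdot,Z_C)$, and $Z_C$ is a compact convex set of dimension at most $m-2$. We put $S_C:=(r_C-\rho_C)_+^2$.

A \emph{packing} of a cube is a family of disjoint capsules which are contained in the cube and cover almost all of it. It is an \emph{$a$-packing} if $\sum_Cr_C^{-a}|C|<\infty$.
\end{definition}

The function $S_C$ solves \eqref{E_S}. It is locally $C^{1,1}$ outside $Z_C$, with $|\nabla^2S_C|\lesssim r_C/\rho_C$. By Steiner's formula, $s\mapsto|\{\rho_C<s\}|$ is a polynomial with non-negative coefficients, divisible by $s^2$. Its derivative is therefore $\lesssim s\,r_C^{-2}|C|$ for $s\le r_C$. It follows that $S_C\in W^{2,p}(\R^m)$ for $p<2$, and that
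\begin{equation}\label{E_capsule}
\int_C\Big(\frac{r_C}{\rho_C}\Big)^pS_C^{-a/2}\lesssim r_C^{-a}|C|\qquad\text{for }0\le p<2,\ 0\le a<1.
\end{equation}

We use the following classical fact \cite{KS43,Boy73}. Consider the curvilinear triangle bounded by three mutually tangent circles, one of which may be a line. The discs of its Apollonian packing cover almost all of it, and their radii satisfy $\sum r_i^s<\infty$ for every $s>\delta$.

Inscribe a disc in a square, and a chain of tangent discs in each corner. What remains is a family of similar curvilinear triangles with geometrically decreasing sizes. So the square has an $a$-packing for every $a<2-\delta$. By subdividing a cube into equal cubes, we can always make the radii of a packing as small as we wish.

\subsection{Blocks}
Let $Q=[-1,1]^m$ and $m=m_1+m_2$ with $m_1\ge2$. For $0<r<1/6$ we call
\[
Q_1\times Q_2:=[-1+3r,1-3r]^m\subset\R^{m_1}\times\R^{m_2}
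\]
the \emph{core}. Take a packing of $Q_1$ with radii at most $r$. We extend each of its capsules $C$ to the capsule $\tilde C\subset\R^m$ with radius $r_C$ and $Z_{\tilde C}=Z_C\times Q_2$. The extended capsules are disjoint, lie in $Q_1\times\R^{m_2}$, and cover almost all of the core. In the core, $S_{\tilde C}(\xi_1,\xi_2)=S_C(\xi_1)$.

The volume of $\{\rho_{\tilde C}<s,\ \xi_2\notin Q_2\}$ is again a polynomial in $s$ with non-negative coefficients, divisible by $s^2$. To see this, split the set according to the nearest face of $Q_2$. At $s=2r_C$ the volume is $\lesssim r_C|C|$. Thus, for $p<2$ and $a<1$,
\begin{equation}\label{E_cap}
\int_{\tilde C\cap\{\xi_2\notin Q_2\}}\Big(\frac{r_C}{\rho_{\tilde C}}\Big)^pS_{\tilde C}^{-a/2}
+\int_{\{r_C<\rho_{\tilde C}<2r_C,\ \xi_2\notin Q_2\}}(\rho_{\tilde C}-r_C)^{-a}\lesssim r_C^{1-a}|C|.
\end{equation}

If $m_2\ge2$, we may also extend a packing of $Q_2$ in the same way. A \emph{block} $\mathsf B$ is the union of the core and of the closures of the extended capsules of one or both families. It is a closed set. Let $\mathcal U$ be the set of rotations $R$ with $|R-\mathrm{Id}|\le r/\sqrt m$. For these, $R\mathsf B\subset\operatorname{int}Q$.

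\begin{lemma}\label{L_rest}
Let $0<a<1$. If $r$ is small in terms of $m$ and $a$, then for every block $\mathsf B$ and every $R\in\mathcal U$ the set $O=\operatorname{int}Q\setminus R\mathsf B$ is a union of non-overlapping cubes $x_j+s_jQ$ with $\sum_js_j^{m-a}\le1/2$.
\end{lemma}

\begin{proof}
The Whitney cubes of $O$ satisfy $\sum s_j^{m-a}\lesssim\int_O\dist(\cdot,\partial O)^{-a}$. The set $O$ lies within distance $Cr$ of both $\partial Q$ and the rotated core. The distances from these two sets therefore contribute $\lesssim r^{1-a}$.

It remains to consider the points $\xi$, in the coordinates of the block, with $\dist(\xi,\mathsf B)<\frac12\dist(\xi,Q_1\times Q_2)$. The nearest point of $\mathsf B$ lies on some $\partial\tilde C$, say of the first family. Then $\xi_2\notin Q_2$, since otherwise that point would be in the core. Also $\dist(\xi,\tilde C)<r_C$, because $\tilde C$ is within distance $r_C$ of the core. By \eqref{E_cap} these points contribute $\lesssim\sum_Cr_C^{1-a}|C|\lesssim r^{1-a}$.
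\end{proof}

The lemma gives a \emph{filling procedure}. In a cube $x+sQ$ we place the block $x+sR\mathsf B$, we divide the rest into cubes, and we repeat. The rotation $R\in\mathcal U$ can be chosen freely in each cube. The resulting blocks $x_j+s_jR_j\mathsf B$ are disjoint, they cover almost all of $x+sQ$, and
\begin{equation}\label{E_fill}
\sum_js_j^{m-a}\le2s^{m-a}.
\end{equation}
Apply the procedure to the block generated by one $a$-packing of a square. We obtain that \emph{a cube of any dimension $m\ge2$ has an $a$-packing for every $0<a<2-\delta$}.

From now until the end of Section \ref{S_sobolev},
\[
m=n-1,\qquad3/2<p<1+\alpha_n,\qquad a=p-1.
\]

\begin{proposition}\label{P_block}
There are a block $\mathsf B$ as in Lemma \ref{L_rest} and a solution $S_0\in W^{2,p}(\R^m)$ of \eqref{E_S} such that $S_0=0$ outside $\mathsf B$, $S_0>0$ a.e. in $\mathsf B$, and
\[
\int_{\mathsf B}(1+|\nabla^2S_0|)^pS_0^{-a/2}<\infty.
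\]
\end{proposition}

\begin{proof}
Take $m_1=2$. If $m\in\{2,3\}$, then $a<2-\delta$. We use one $a$-packing and put $S_0=\sum S_{\tilde C}$. The claim follows from \eqref{E_capsule}.

Let $m\ge4$. Since $a/2<1/2<2-\delta$, both $Q_1$ and $Q_2$ have $(a/2)$-packings. Let $S_1$ and $S_2$ be the sums of the functions $S_{\tilde C}$ over the two families, and put $S_0=S_1+S_2$. Capsules of different families meet only in the core. There $S_1$ depends only on $\xi_1$, and $S_2$ only on $\xi_2$. So $S_0$ solves \eqref{E_S}. The series converges in $W^{2,p}$ by \eqref{E_capsule} with $a=0$.

The integral outside the core is finite by \eqref{E_cap}. Almost everywhere in the core,
\[
(1+|\nabla^2S_0|)^pS_0^{-a/2}\lesssim\Big[(1+|\nabla^2S_1|)^pS_1^{-a/4}\Big]\Big[(1+|\nabla^2S_2|)^pS_2^{-a/4}\Big].
\]
The first factor is integrable on $Q_1$, and the second on $Q_2$, by \eqref{E_capsule} with $a/2$ in place of $a$.
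\end{proof}

\subsection{Filling a region}
Lorentz transformations will introduce a singular weight. We control it with the rotations.

\begin{proposition}\label{P_fill}
Let $M\ge1$ and $\sigma>0$. Let $\omega\subset B_M\subset\R^m$ be open, with boundary contained in at most $M$ spheres or hyperplanes. Let $w$ be a vector field on the $1/M$-neighborhood of $\omega$ such that $|w|+|\nabla w|\le M$ and $|w(\xi)|\ge|\xi-\xi_*|/M$ for some point $\xi_*$. Put $\hat w=w/|w|$.

Then there is a Lipschitz solution $S\in W^{2,p}(\R^m)$ of \eqref{E_S} with $S=0$ outside $\omega$ and $0<S\le\sigma^2$ a.e. in $\omega$, such that
\begin{equation}\label{E_weight}
\int_\omega(1+|\nabla^2S|)^p\,G^{-a}\,|w(\xi_0)|^{-a}\,|\nu+\hat w(\xi_0)|^{3-2p}\,d\xi\le C(m,p,M,\sigma).
\end{equation}
Here $G=\sqrt S$, $\nu=\nabla G$ and $\xi_0=\xi-G\nu$.
\end{proposition}

\begin{proof}
Take the Whitney cubes of $\omega\setminus\{\xi_*\}$ and subdivide them by a large fixed factor. Apply the filling procedure to each of the resulting cubes $Q'$. On the block $x+sR\mathsf B$ put $S(x+sR\eta)=s^2S_0(\eta)$. Then $S\le\sigma^2$. For $\xi$ in a block contained in $Q'$ we have $|w(\xi_0)|\gtrsim\dist(Q',\xi_*)$.

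We now choose $R$. Fix $\eta\in\mathsf B$, and let $G_0,\nu_0$ be the values of $\sqrt{S_0}$ and of its gradient at $\eta$. At the corresponding point $\xi$ we have $\nu=R\nu_0$ and
\[
\hat w(\xi_0)=V(R):=\hat w\big(x+sR(\eta-G_0\nu_0)\big).
\]
The map $V$ is defined on all of $SO(m)$. Its Lipschitz constant is $\lesssim s/\dist(Q',\xi_*)$, which we can make as small as we wish.

Let $R_t$ be the rotation by the angle $t$ in a plane containing $\nu_0$. For every $R$, the point $RR_t\nu_0$ runs through a great circle with unit speed, while $V(RR_t)$ has speed at most $1/10$. Hence the set of $t\in[0,2\pi]$ with $|RR_t\nu_0+V(RR_t)|<h$ has measure $\lesssim h$. Since $2p-3<1$, the invariance of the Haar measure gives
\[
\int_{SO(m)}|R\nu_0+V(R)|^{3-2p}\,dR\lesssim1,
\]
uniformly in $\eta$. By Fubini's theorem and Proposition \ref{P_block}, there is $R\in\mathcal U$ for which the block contributes $\lesssim s^{m-a}\dist(Q',\xi_*)^{-a}$ to \eqref{E_weight}.

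By \eqref{E_fill}, the integral in \eqref{E_weight} is therefore
\[
\lesssim\int_\omega\dist(\xi,\partial\omega\cup\{\xi_*\})^{-a}\,|\xi-\xi_*|^{-a}\,d\xi.
\]
The part of this integral where $|\xi-\xi_*|\approx h$ is $\lesssim h^{m-2a}$. Since $2a<2\le m$, we can sum over dyadic values of $h$. Finally, the series defining $S$ converges in $W^{2,p}$, because the blocks are disjoint and have finite total volume.
\end{proof}

\section{Removal of the fold between two cones}\label{S_fold}

\subsection{Graphs in Minkowski space}
We endow $\R^{n,1}=\{(x,t)\}$ with the quadratic form $q(x,t)=|x|^2-t^2$. A function is $1$-Lipschitz exactly when $q(P-P')\ge0$ for all points $P,P'$ of its graph. A \emph{similarity} is an affine map which multiplies $q$ by a positive constant and preserves the time orientation. Similarities map graphs of $1$-Lipschitz functions on $\R^n$ to graphs of the same kind.

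\begin{lemma}\label{L_conformal}
Let $\Psi$ be a diffeomorphism between open subsets of $\R^{n,1}$ which preserves the time orientation and satisfies $q(d\Psi X)=\mu^2q(X)$. Suppose that $\Psi$ maps the graph of a solution $\hat u\in W^{2,p}_\loc$ of the eikonal equation onto the graph of a Lipschitz function $u$. Put $L=(\nabla\hat u,1)$ and $\lambda=d(t\circ\Psi)(L)>0$. Then $u\in W^{2,p}_\loc$, $|\nabla u|=1$ a.e., and at almost all corresponding points
\[
dx=\mu^{n-1}\lambda\,d\hat x,\qquad\qquad|\nabla^2u|\lesssim\lambda^{-1}\big(|\nabla^2\hat u|+|d\log\mu(L)|\big).
\]
\end{lemma}

\begin{proof}
The change of variables $\hat x\mapsto x$ is locally bi-Lipschitz. The tangent hyperplanes of the two graphs are null, and $(\nabla u,1)=\lambda^{-1}d\Psi(L)$. This gives $u\in W^{2,p}_\loc$. By the chain rule, the two formulas are algebraic statements about the $2$-jet of $\hat u$. Every jet with $|\nabla\hat u|=1$ and $\nabla^2\hat u\,\nabla\hat u=0$ belongs to a smooth local solution, so we may assume that $\hat u$ is smooth.

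Its graph is then ruled by null lines with direction $L$, which $\Psi$ maps to null lines. Let $X$ be the variation field of a family of these lines. The number $q(X)$ does not change if we add a multiple of $L$ to $X$, so we may take $X$ horizontal and orthogonal to $\nabla\hat u$. The derivative of $\frac12\log q(X)$ with respect to time along the line is then $\nabla^2\hat u[X,X]/|X|^2$. The map $\Psi$ multiplies $q(X)$ by $\mu^2$, and it multiplies time increments along the line by $\lambda$. Both formulas follow.
\end{proof}

\subsection{The construction}
For $V=(y,s)$ we call $c_V(x)=s-|x-y|$ the \emph{cone} with vertex $V$. Let $V_\pm=(\pm e_n,0)$ and $c=\max\{c_{V_+},c_{V_-}\}$. The fold of the graph of $c$ is the hyperboloid
\[
H=\big\{(x,t):x_n=0,\ t=-\sqrt{1+|x|^2}\big\}.
\]
For $\omega\subset H$ we denote by $\mathcal D(\omega)$ the union of the segments which join the points of $\omega$ to $V_\pm$, with the vertices removed. We write $\pi(x,t)=x$.

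\begin{proposition}\label{P_fold}
Let $M\ge1$ and $\sigma>0$. Let $\omega\subset H\cap B_M$ be relatively open, with boundary contained in at most $M$ light cones $\{q(\cdot-V)=0\}$, $V\ne V_\pm$. Let $A$ be a similarity which multiplies $q$ by $\ell^2$, and write
\[
t\circ A=\mathrm{const}+\ell\,\Gamma\,(t+v\cdot x),\qquad|v|<1,\quad\Gamma=(1-|v|^2)^{-1/2}.
\]
Put $D=\pi A(\mathcal D(\omega))$. There is a $1$-Lipschitz function $u$ on $\R^n$ with $|\nabla u|=1$ a.e. and with the following properties:
\begin{enumerate}
\item over the complement of $D$, the graph of $u$ coincides with $A(\graph c)$;
\item $A^{-1}$ maps the graph of $u|_D$ into the $\sigma$-neighborhood of $\mathcal D(\omega)$;
\item $u\in W^{2,p}_\loc$ outside $\pi A\big(\{V_\pm\}\cup(H\setminus\omega)\big)$;
\item $\int_D|\nabla^2u|^p\le C(n,p,M,\sigma)\,\ell^{n-p}\,\Gamma^{1-p}$.
\end{enumerate}
\end{proposition}

\begin{proof}
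\emph{Step 1: flattening the fold.} On a second copy of $\R^{n,1}$ we use coordinates $P=(\xi,z,\tau)$, with $\xi=(y,k)\in\R^{m-1}\times\R$ and with time $\tau$. Put $N=k+\tau$. On $\{N>0\}$ define
\[
\Phi(P)=\frac1N\Big(y,\ \frac{q(P)-1}2,\ z,\ -\frac{q(P)+1}2\Big),
\]
where the last entry is the time. A direct computation gives
\[
q\big(\Phi(P)-\Phi(P')\big)=\frac{q(P-P')}{NN'},\qquad\qquad q\big(\Phi(P)-V_\pm\big)=\frac{2(\tau\mp z)}N.
\]
So $\Phi$ is conformal with factor $1/N$, and it preserves the time orientation.

The map $\xi\mapsto\Phi(\xi,0,0)$, $k>0$, is the half-space model of the hyperbolic space $H$. For fixed $\xi$, the two half-lines $\{\tau=|z|\}$ are mapped onto the segments from $\Phi(\xi,0,0)$ to $V_\pm$. We identify $\omega$ with its image in this model. It lies in a fixed compact subset of $\{k>0\}$. Its boundary is contained in at most $M$ spheres, hyperplanes or points.

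\emph{Step 2: the weight.} Let $\hat v$ be a unit vector with $v=|v|\hat v$, and put
\[
T(x,t)=t+\hat v\cdot x,\qquad\qquad w(\xi)=\nabla_\xi(T\circ\Phi)(\xi,0,0).
\]
Fix a closed geodesic ball of $H$, depending only on $M$, which contains the unit neighborhood of $\omega$. On this ball $T\le-1/C$. Along unit speed geodesics of $H$ we have $T''=T$, so $T$ is uniformly concave on the ball. If $\xi_*$ is its maximum point in the ball, it follows that $|w(\xi)|\gtrsim|\xi-\xi_*|$ there. Moreover $w$ and $\nabla w$ are bounded.

Let $S$ be given by Proposition \ref{P_fill}, with $\sup S$ small, and put
\[
\hat u(\xi,z)=\sqrt{z^2+S(\xi)}.
\]
Then $|\nabla\hat u|=1$ a.e. The Hessians of $\sqrt{z^2+S+h}$, $h>0$, are $\lesssim(1+|\nabla^2S|)/\hat u$. The $p$-th power of this bound is integrable on $\omega\times\R$, because $\int_\R\hat u^{-p}dz\approx G^{-a}$ and the last two factors in \eqref{E_weight} are bounded from below. Letting $h\to0$, we find that $\hat u\in W^{2,p}_\loc$ outside $(\R^m\setminus\omega)\times\{0\}$, with
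\begin{equation}\label{E_hess}
|\nabla^2\hat u|\lesssim\frac{1+|\nabla^2S|}{\hat u}.
\end{equation}

\emph{Step 3: definition of $u$.} Define a map $F$ on the graph of $c$ by
\[
F\big(\Phi(\xi,z,|z|)\big)=\Phi\big(\xi,z,\hat u(\xi,z)\big)\qquad\text{for }\xi\in\omega,
\]
and let $F$ be the identity outside $\mathcal D(\omega)$. This map moves points by $\lesssim\sup G$. It is continuous, also at the vertices, because the right-hand side tends to $V_\pm$ as $z\to\pm\infty$. The moved points satisfy $|x_n|=|z|/N<1$.

Away from the vertices, nearby distinct points have distinct images $P,P'$ with $q(P-P')\ge0$. Thus $\pi\circ F$ is locally injective there. By invariance of domain, it is a proper local homeomorphism from $\graph c\setminus\{V_\pm\}$ to $\R^n\setminus\{\pm e_n\}$. The target is simply connected, since $n\ge3$, so $\pi\circ F$ is a homeomorphism. Hence $F(\graph c)$ is the graph of a $1$-Lipschitz function.

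We define $u$ by $\graph u=AF(\graph c)$. The map $\pi AF$ is a bijection onto $\R^n$ and agrees with $\pi A$ outside $\mathcal D(\omega)$. It therefore maps $\mathcal D(\omega)$ onto $D$. This proves (1) and (2). Property (3) and the eikonal equation follow from Lemma \ref{L_conformal} with $\Psi=A\circ\Phi$.

\emph{Step 4: the estimate.} In Lemma \ref{L_conformal} we have $\mu=\ell/N$, so $|d\log\mu(L)|\le2/N\le2/\hat u$. Since $1+v\cdot e\ge\frac12(1+\hat v\cdot e)$ for unit vectors $e$,
\[
\lambda\ge\tfrac12\ell\,\Gamma\lambda_0,\qquad\text{where }\lambda_0:=d(T\circ\Phi)(L).
\]
For $\xi\in\omega$ write $z=G\sinh\varphi$. Then
\[
\hat u=G\cosh\varphi,\qquad dz=\hat u\,d\varphi,\qquad L=\frac{(\nu,\sinh\varphi,\cosh\varphi)}{\cosh\varphi}.
\]
The null line through $(\xi,z,\hat u)$ with direction $L$ contains the point $(\xi_0,0,0)$, where $\xi_0=\xi-G\nu=:(y_0,k_0)$. Along a null line both $N$ and $N\,(T\circ\Phi)$ are affine. Hence $N^2\,d(T\circ\Phi)(L)$ is constant along it.

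At $(\xi_0,0,0)$ the differential of $T\circ\Phi$ is a null covector $(w(\xi_0),b,b')$, with $b'>0$ and $b'^2-b^2=|w(\xi_0)|^2$. Therefore, for some $\varphi_0=\varphi_0(\xi)$,
\[
\lambda_0=\frac{k_0^2}{N^2}\,|w(\xi_0)|\,\frac{\cosh(\varphi-\varphi_0)+\nu\cdot\hat w(\xi_0)}{\cosh\varphi}.
\]
We insert this formula and \eqref{E_hess} into Lemma \ref{L_conformal}. The powers of $\cosh\varphi$ cancel. The remaining power of $N$ is $N^{2p-1-n}$, which is bounded because $N\ge k\gtrsim1$ and $2p-1<3\le n$. We get
\[
\int_D|\nabla^2u|^p\lesssim\ell^{n-p}\Gamma^{1-p}\int_\omega(1+|\nabla^2S|)^pG^{-a}|w(\xi_0)|^{-a}\int_\R\frac{d\varphi}{\big(\cosh\varphi+\nu\cdot\hat w(\xi_0)\big)^{a}}\,d\xi.
\]
Now $\cosh\varphi+\nu\cdot\hat w=(\cosh\varphi-1)+\frac12|\nu+\hat w|^2$ and $a>1/2$. The inner integral is thus $\lesssim|\nu+\hat w(\xi_0)|^{3-2p}$, and (4) follows from \eqref{E_weight}.
\end{proof}

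\section{Construction of Sobolev solutions}\label{S_sobolev}

\begin{proof}[Proof of Theorem \ref{T_sobolev}]
Let $\Sigma$ be the graph of $U$. Put
\[
\beta=\sqrt{1-|\nabla U|^2},\qquad|\xi|_x^2=|\xi|^2-(\nabla U(x)\cdot\xi)^2,\qquad\ell=\kappa\beta/K,
\]
where $\kappa=\kappa(n)>0$ is small. We also regard $\beta$ and $\ell$ as functions on $\Sigma$.

\emph{Step 1: normalized frames.} Fix $P=(x_0,U(x_0))$. In this step $\beta$ and $\ell$ are evaluated at $x_0$. Let $h$ be the difference between $U$ and its affine approximation at $x_0$. We claim that for $|x-x_0|_{x_0}\le200\,\ell$
\begin{equation}\label{E_flat}
|\nabla h(x)\cdot\xi|\lesssim\kappa\beta|\xi|_{x_0},\qquad\qquad\big||\xi|_x^2-|\xi|_{x_0}^2\big|\lesssim\kappa|\xi|_{x_0}^2.
\end{equation}
As long as $|\cdot|_x\le2|\cdot|_{x_0}$ along the segment from $x_0$, the first inequality follows from \eqref{E_curv}. It implies the second one, since $|\nabla U(x_0)\cdot\xi|\le|\xi|_{x_0}/\beta$. For small $\kappa$ the claim follows by continuity. The determinant of the form $|\cdot|_x^2$ is $\beta(x)^2$, so also $\beta(x)/\beta(x_0)=1+O(\kappa)$.

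Choose coordinates $(\tilde x,\tilde t)$, related to $(x,t)$ by a similarity, in which $P$ is the origin, the tangent plane of $\Sigma$ at $P$ is horizontal, and the unit of length is $\ell$. We call them the \emph{frame of $P$}. In this frame
\begin{equation}\label{E_frame}
t=U(x_0)+\frac\ell\beta\,(\tilde t+v\cdot\tilde x),\qquad\qquad(0,1)\ \text{has coordinates}\ \frac1{\ell\beta}(-v,1),
\end{equation}
where $|v|=|\nabla U(x_0)|$. The surface $\Sigma$ is the graph of a $1$-Lipschitz function $\tilde U$. By \eqref{E_flat} and \eqref{E_frame}, for small $\kappa$ we have $|\nabla\tilde U|\le1/100$ on $B_{100}$. Over this ball the function $\ell$ differs from $\ell(P)$ by at most one percent. In particular
\begin{equation}\label{E_far}
|\tilde U(y)-\tilde U(\tilde x)|\le|y-\tilde x|-0.99\min\{|y-\tilde x|,50\}\qquad\forall\tilde x\in B_{50},\ y\in\R^n.
\end{equation}

\emph{Step 2: a maximum of cones.} Let $\mathcal V\subset\Sigma$ be a maximal set such that
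\[
q(V-V')\ge\min\{\ell(V),\ell(V')\}^2\qquad\text{for distinct }V,V'\in\mathcal V.
\]
In every frame, the projections of the points of $\mathcal V$ in $B_{100}$ are $0.9$-separated. By maximality and \eqref{E_far}, every point of $B_{50}$ is within distance $1.1$ of one of them.

Let $u_0=\sup_{V\in\mathcal V}c_V$. The graph of $u_0$ is the boundary of the union of the pasts of the points of $\mathcal V$, so its definition does not depend on the frame. By \eqref{E_far}, in every frame $\tilde U-1.2\le\tilde u_0\le\tilde U$ on $B_{50}$, and only vertices within distance $2$ attain the supremum there.

Consequently the supremum is locally a finite maximum. The \emph{cell} of $V$ is the part of the graph of $u_0$ where $u_0=c_V$. It is star-shaped with respect to $V$. In the frame of $V$ it lies over $B_2$, and it meets a bounded number of other cells.

For $V\ne V'$ let $\omega_{VV'}$ be the part of the graph where exactly $c_V$ and $c_{V'}$ attain the maximum. Suppose that it is not empty. In the frame of $V$, the point $V'$ lies over $B_4$ and $q(V-V')\ge0.9$. So there is a similarity, bounded and with bounded inverse, which takes $V,V'$ to $V_\pm$. After this change of coordinates, $\omega_{VV'}$ satisfies the assumptions of Proposition \ref{P_fold} with $M=M(n)$. By \eqref{E_frame}, the similarity $A$ leading back to the original coordinates has parameters comparable to $\ell(V)$ and $\Gamma\approx1/\beta(V)$.

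\emph{Step 3: removal of the folds.} Let $u_{VV'}$ and $D_{VV'}$ be given by Proposition \ref{P_fold}, with $\sigma=\sigma(n)$ small. Let $Z$ be the closed set consisting of the projections of the vertices and of the points where at least three cones attain the maximum. By Step 1 of the proof of Proposition \ref{P_fold}, the latter points lie in a locally finite union of submanifolds of codimension at least two. So $\Hs^{n-1}(Z)=0$.

Each ray of the cone $c_V$ leaves the cell of $V$ at exactly one point. Hence the sets $D_{VV'}$ are pairwise disjoint, and they cover almost all of $\R^n$. We define
\[
u=u_0+\sum_{\{V,V'\}}\big(u_{VV'}-\max\{c_V,c_{V'}\}\big).
\]
The sum is locally finite and $u=u_{VV'}$ on $D_{VV'}$. Thus $|\nabla u|=1$ a.e.

Near a point of $\pi(\omega_{VV'})$ we have $u=u_{VV'}$. Near a point outside $Z$ where only one cone attains the maximum, $u_0$ and each term of the sum belong to $W^{2,p}$. So $u\in W^{2,p}_\loc(\R^n\setminus Z)$.

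By Proposition \ref{P_fold}, the projected cell of $V$ contributes to $\int|\nabla^2u|^p$ at most a constant times
\[
\ell^{n-p}\beta^{p-1}\approx K^p\,\ell^n/\beta,
\]
evaluated at $V$. The ellipsoids $\{|x-\pi V|_{\pi V}<\ell(V)/3\}$ are disjoint, and their volume is $\approx\ell^n/\beta$. Both the ellipsoid and the projected cell lie within Euclidean distance $C\ell/\beta\lesssim1/K$ of $\pi V$. Summing over $V$ gives $\int_B|\nabla^2u|^p\lesssim K^p|B|$. Since $\nabla u$ is bounded and $\Hs^{n-1}(Z)=0$, the set $Z$ is removable and $u\in W^{2,p}_\loc(\R^n)$.

Finally, every point $(x,u(x))$ is within distance $5$ of the origin in the frame of some $V\in\mathcal V$. The line through this point with direction $(-v,1)$ meets the almost horizontal surface $\Sigma$ over $B_{50}$. By \eqref{E_frame}, this means that $|u(x)-U(x)|\lesssim\ell(V)\beta(V)\approx\beta(x)^2/K$.
\end{proof}

\section{The lower bound}\label{S_lower}

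\begin{proof}[Proof of Theorem \ref{T_lower}]
The first assertion follows from $\int_\Omega\Delta u=-\Hs^{n-1}(\partial\Omega)$. For the second one, by approximation in $W^{2,2}\cap W^{1,4}$ we may assume that $u\in C^2(\overline\Omega)$ and $u=d$ near $\partial\Omega$. Put
\[
W=1-|\nabla u|^2,\qquad f=d-u,\qquad E=1+\e^{-1}F_\e(u,\Omega),\qquad\eta=\sqrt\e.
\]
Then $\int|\nabla^2u|^2\le E$ and $\int W^2\le\e^2E$. Since $|\nabla d|=1$,
\begin{equation}\label{E_transport}
2\nabla d\cdot\nabla f=W+|\nabla f|^2.
\end{equation}
We denote by $j=|\nabla d^+-\nabla d^-|$ the size of the jump on $J$.

\emph{Step 1: integration along the rays of $d$.} By semiconcavity, $\nabla^2d\le C\,\mathrm{Id}$ in the sense of measures. For large $M$ we therefore have
\[
\dv\big(e^{-Md}\nabla d\big)\le-e^{-Md}\big(\mathscr L^n+j\,\Hs^{n-1}\llcorner J\big).
\]
Hence every Lipschitz function $h\ge0$ with compact support in $\Omega$ satisfies
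\begin{equation}\label{E_rays}
\int_\Omega h\,dx+\int_Jh\,j\,d\Hs^{n-1}\lesssim\int_\Omega(\nabla d\cdot\nabla h)_+\,dx.
\end{equation}
Take $h=f_-^2$. By \eqref{E_transport}, $\nabla d\cdot\nabla h\le f_-|W|$, and we obtain
\begin{equation}\label{E_negative}
\int_\Omega f_-^2\lesssim\int_\Omega W^2\le\e^2E.
\end{equation}

\emph{Step 2: a Lions--Villani inequality with a fold term.} The field $X=|\nabla f|^2\nabla f$ is bounded, has compact support, and belongs to $BV$. We compute its divergence with the chain rule \cite{AFP00}.

For the diffuse part we use $\nabla^2d\le C\,\mathrm{Id}$ and the positivity of the matrix $|\nabla f|^2\mathrm{Id}+2\nabla f\otimes\nabla f$. For the jump part we use that the jump of $\nabla f$ is $-j$ times the normal, together with the inequality $(|b|^2b-|b'|^2b')\cdot(b-b')\ge\frac14|b-b'|^4$. We get
\[
\dv X\le C|\nabla f|^2(1+|\nabla^2u|)\,\mathscr L^n-\tfrac14j^3\,\Hs^{n-1}\llcorner J.
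\]
Test this inequality with $\psi=(\max\{f,-\eta\}+2\eta)^{-1}$, and put
\[
I=\int_{\{f>-\eta\}}\psi^2|\nabla f|^4,\qquad\qquad I'=\int_{\{f\le-\eta\}}\psi^2|\nabla f|^4.
\]
Since $-\int\nabla\psi\cdot X=I$, the Cauchy--Schwarz inequality gives
\[
I+\frac14\int_J\psi\,j^3\,d\Hs^{n-1}\lesssim(I+I')^{1/2}E^{1/2}.
\]
By \eqref{E_negative} and the bound $|\nabla f|^4\lesssim1+W^2$, we have $I'\lesssim\eta^{-4}\e^2E=E$. Therefore
\begin{equation}\label{E_LV}
I+\int_J\psi\,j^3\,d\Hs^{n-1}\lesssim E.
\end{equation}

\emph{Step 3: conclusion.} Take $h=\log(1+f_+/\eta)$ in \eqref{E_rays}. By \eqref{E_transport},
\[
(\nabla d\cdot\nabla h)_+\le\frac{|W|}\eta+\psi|\nabla f|^2\,\mathbf 1_{\{f>0\}}.
\]
Together with \eqref{E_LV}, this gives $\int_Jh\,j\,d\Hs^{n-1}\lesssim\sqrt E$.

Fix a set $J_0\subset J$ of finite positive measure on which $j$ is bounded away from zero. We have $h\ge-\log(2\eta\psi)$. By Jensen's inequality and \eqref{E_LV}, the mean of $h$ on $J_0$ is at least $\log(1/\eta)-\log(CE)$. Hence
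\[
\tfrac12\log\frac1\e\le C\sqrt E+\log(CE)\lesssim\sqrt E,
\]
which is the claim.
\end{proof}

Theorem \ref{T_main} follows from Theorems \ref{T_upper} and \ref{T_lower}.

\section{The periodic slab}\label{S_slab}

The argument of Section \ref{S_lower} applies without change to $\Omega=(0,2)\times\T^{n-1}$, where $d=\min\{t,2-t\}$ and $t$ is the first coordinate. For the upper bound we need a periodic solution with finite Dirichlet energy.

\begin{lemma}\label{L_periodic}
For some $N$ there is $\Theta\in W^{2,2}(\T^N)$ with $\Theta\ge0$ and $|\nabla\Theta|=1$ a.e.
\end{lemma}

\begin{proof}
Inscribe a ball in the unit cube of $\R^3$. The sides $s_j$ of the Whitney cubes of the remainder satisfy $\sum s_j^3<1$, and $\sum s_j^{3-b}<\infty$ for $b<1$. So $\sum s_j^{3-b}<1$ for some $b\in(0,1)$. By iteration we obtain a $b$-packing of the cube by balls.

Let $S=\sum S_C$, extended periodically. The centers of the balls have codimension three, so \eqref{E_capsule} holds for them also with $p=2$. Thus $S\in W^{2,2}(\T^3)$ and $(1+|\nabla^2S|)^2S^{-b/2}$ is integrable. Choose an integer $k\ge2/b$ and put
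\[
\Theta(z_1,\dots,z_k)=\big(S(z_1)+\dots+S(z_k)\big)^{1/2},\qquad z_i\in\T^3.
\]
Then $|\nabla\Theta|=1$ a.e. As in the proof of \eqref{E_hess},
\[
|\nabla^2\Theta|^2\lesssim\prod_{i=1}^k\big(1+|\nabla^2S(z_i)|\big)^2S(z_i)^{-1/k},
\]
and the right-hand side is integrable.
\end{proof}

For $1/b\in\mathbb N$ let $\Theta_b(z)=b\,\Theta(z/b)$. Suppose that $F(t,\gamma_1,\gamma_2)$ solves the eikonal equation in three variables. Then so does $F(t,\Theta_b(z),\Theta_{b'}(z'))$ in the variables $(t,z,z')\in\R\times\T^N\times\T^N$. Here $F$ is needed only for small $\gamma_1,\gamma_2\ge0$, and it need not satisfy any boundary condition. This allows us to pass smoothly from one pattern to another.

\begin{lemma}\label{L_switch}
There is $c>0$ with the following property. For $L>0$ and $0<\beta\le1/4$ there is a smooth solution of $|\nabla F|=1$ on $\R\times[0,cL\beta]^2$ such that $|\nabla^2F|\lesssim1/L$, $|\partial_{\gamma_i}F|\lesssim\beta$, and
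\[
\nabla F=\big(\sqrt{1-\beta^2},\,\beta,\,0\big)\ \text{ for }t\le0,\qquad\nabla F=\big(\sqrt{1-4\beta^2},\,0,\,2\beta\big)\ \text{ for }t\ge L.
\]
\end{lemma}

\begin{proof}
We first change the slopes in $(\gamma_1,\gamma_2)$ from $(\beta,0)$ to $(\beta,\beta)$. Let $B(t)$ increase smoothly from $0$ to $\beta$ on $[L/8,3L/8]$, and let $A'=\sqrt{1-\beta^2-B^2}$. We solve the Cauchy problem
\[
F(t,0,\gamma_2)=A(t)+B(t)\gamma_2,\qquad\partial_{\gamma_1}F>0.
\]
In the variables $t=L\tau$, $\gamma=L\beta\gamma'$, $F=t+L\beta^2\phi$, the equation reads
\[
2\phi_\tau+\beta^2\phi_\tau^2+|\nabla_{\gamma'}\phi|^2=0.
\]
The derivatives of the data are bounded uniformly in $\beta$ and $L$. For small $|\gamma_2'|$ we have $\partial_{\gamma_1'}\phi\ge1/2$ on the initial surface. The method of characteristics gives a solution with uniformly bounded first and second derivatives for $\gamma'\in[0,c]^2$. If $c$ is small, the solution is affine for $\tau\le1/16$ and for $\tau\ge7/16$.

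On $[L/2,L]$ we pass from $(\beta,\beta)$ to $(0,2\beta)$ in the same way, with the Cauchy data $A(t)+B(t)\gamma_1$ on $\{\gamma_2=0\}$. Now $B$ goes from $\beta$ to $0$ and $A'=\sqrt{1-B^2-\tilde B^2}$, where $\tilde B$ goes from $\beta$ to $2\beta$. Scaling back gives the bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_slab}]
Let $n\ge n_1:=2N+1$. Our competitor depends only on $(t,z,z')$. Put
\[
k=\lceil\log_2(1/\e)\rceil,\qquad L=\frac1{k+3},\qquad\beta_i=2^{i-k-2}\quad(0\le i\le k).
\]
Choose $b_i\approx L\beta_i$ with $1/b_i\in\mathbb N$, and so small that $\Theta_{b_i}\le cL\beta_i/2$. Let $\gamma_i=\Theta_{b_i}(z)$ for even $i$, and $\gamma_i=\Theta_{b_i}(z')$ for odd $i$. We call $\sqrt{1-\beta_i^2}\,t+\beta_i\gamma_i+\mathrm{const}$ the $i$-th state.

On $0\le t\le L$ we join the function $t$ to the state $0$ by a cutoff in $t$. There $|1-|\nabla u|^2|\lesssim\beta_0^2\le\e^2$, and the mean of $|\nabla^2u|^2$ is $\lesssim L^{-2}$.

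On the next $k$ intervals of length $L$ we pass from the state $i$ to the state $i+1$ by Lemma \ref{L_switch}. On each of them $u$ is an exact solution, and
\[
|\nabla^2u|\lesssim L^{-1}+\beta_i\big(|\nabla^2\gamma_i|+|\nabla^2\gamma_{i+1}|\big).
\]
The mean of $|\nabla^2u|^2$ is again $\lesssim L^{-2}$.

On one more interval we pass from the state $k$, for which $\beta_k=1/4$, to $\gamma_k+\mathrm{const}$. We use the Cauchy problem with data $A(t)$ on $\{\gamma_k=0\}$, where $A'$ decreases from $\sqrt{15}/4$ to $0$. It is uniformly non-characteristic, so after decreasing $c$ the same bound holds. The function $u$ is then independent of $t$ up to $t=1$, and we reflect it across $\{t=1\}$.

We have obtained $u\in\Lambda(\Omega)$ with $F_\e(u,\Omega)\lesssim\e L^{-2}+\e^3\lesssim\e\log^2(1/\e)$.
\end{proof}

\end{document}
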